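\documentclass[reqno,11pt]{amsart}

\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Quadratic estimates and Euclidean distances]{Quadratic estimates for twisted norms and \\ Euclidean distances in spaces of nontrivial type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By John's theorem, an $n$-dimensional normed space is at distance at most $\sqrt n$ from Euclidean space. For the subspaces of a fixed Banach space of nontrivial type, Milman and Wolfson improved this to $o(\sqrt n)$, and it is a classical problem whether the improvement is always by a power of $n$. We show that it is not, even in uniformly convex spaces. For $1<p<2<q<\infty$ we construct a superreflexive space of type $p$ and cotype $q$ with $n$-dimensional subspaces at distance at least of order $n^{1/p-1/q}$ if $\frac1p-\frac1q<\frac12$, and at least of order $\sqrt n/(\log n)^{1-1/p+1/q}$ otherwise. The first order is optimal, and we prove that the second is optimal up to a power of $\log\log n$. The same lower bounds hold for projection constants. The construction rests on a quadratic estimate for the dyadic blocks of a matrix and its transpose.
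\end{abstract}

\maketitle

AMS Classification 46B07, 46B20, 46M18, 47B06. \medskip

\section{Introduction}

How far a Banach space $X$ is from a Hilbert space, locally, is measured by the two sequences
\begin{equation}\label{Eq_dn}
d_n(X):=\sup_{\dim E\leq n}d\big(E,\ell_2^{\dim E}\big)\qquad\text{and}\qquad\lambda_n(X):=\sup_{\dim E\leq n}\inf_P\Vert P\Vert.
\end{equation}
Here $E$ runs through the subspaces of $X$, $d$ is the Banach--Mazur distance, and $P$ runs through the projections of $X$ onto $E$. Both numbers are at most $\sqrt n$, by the theorems of F. John and of M. Kadec and M. Snobar, see \cite{TJ}. The space $\ell_1^n$ is at distance exactly $\sqrt n$ from $\ell_2^n$. V. Milman and H. Wolfson \cite{MW} showed that this example is the only reason for extremal growth: $d_n(X)=o(\sqrt n)$ holds if and only if $X$ does not contain the spaces $\ell_1^n$ uniformly, that is, if and only if $X$ has type $p$ for some $p>1$. See also G. Pisier \cite{P78}. \medskip

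In the classical examples much more is true. D. Lewis \cite{Lewis} proved $d_n(L_p)\leq n^{|1/p-1/2|}$. There is also a gain by a power of $n$ in Banach lattices of nontrivial type and, more generally, in complex interpolation spaces between a Hilbert space and a Banach space, see \cite{P79,P10}. For an arbitrary space of type $p$ and cotype $q$, H. K\"onig, J. Retherford and N. Tomczak-Jaegermann \cite{KRT} obtained
\begin{equation}\label{Eq_KRT}
d_n(X)\leq C\,n^{\frac1p-\frac1q},
\end{equation}
which improves on John's bound only if $\frac1p-\frac1q<\frac12$. This left the following problem, see \cite{P78} and \cite[Problem 27.6]{TJ}. \medskip

\begin{center}
\textit{Does every Banach space of nontrivial type satisfy $d_n(X)\leq Cn^\alpha$ for some $\alpha<\frac12$?}
\end{center}
\medskip

The problem has reappeared in the study of group actions on Banach spaces, where such a bound serves as a hypothesis for strong property (T), see \cite{Salle,LMS}. To our knowledge it has remained open, also for uniformly convex spaces. The best lower bound under type $p$ and cotype $q$ that we know of is the order $n^{\max\{1/p-1/2,\,1/2-1/q\}}$ of the space $\ell_p\oplus\ell_q$. \medskip

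In this paper we answer the question in the negative and determine the extremal growth almost exactly. Throughout, we fix $1<p<2<q<\infty$ and write
\begin{equation}\label{Eq_rho}
\beta:=1-\frac1p+\frac1q\qquad\text{and}\qquad\rho(n):=\begin{cases} n^{\frac1p-\frac1q}, & \text{if }\frac1p-\frac1q<\frac12, \\[1mm] \dfrac{\sqrt n}{(\log(n+1))^\beta}, & \text{if }\frac1p-\frac1q\geq\frac12. \end{cases}
\end{equation}
Our main result, Theorem~\ref{thm_Main}, consists of the following three statements. \medskip

\begin{enumerate}
\item[i)] There is a separable superreflexive space $X$ of type $p$ and cotype $q$, and some $c_0>0$, with
\begin{equation*}
d_n(X)\geq c_0\rho(n)\qquad\text{and}\qquad\lambda_n(X)\geq c_0\rho(n),\qquad n\geq 2.
\end{equation*}

\item[ii)] Some nuclear operator on this space has eigenvalues which are not $s$-summable for any $s\geq 1$ with $\frac1s>\max\{\beta,\frac12\}$. \medskip

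\item[iii)] Every Banach space $X$ of type $p$ and cotype $q$ satisfies
\begin{equation*}
d_n(X)\leq C\sqrt n\,\Big(\frac{\log\log n}{\log n}\Big)^\beta,\qquad n\geq 3.
\end{equation*}
\end{enumerate}

\medskip For instance, $p=\frac43$ and $q=4$ give a uniformly convex space with $d_n(X)\geq c_0\sqrt{n/\log n}$. If $\frac1p-\frac1q<\frac12$, then i) shows that \eqref{Eq_KRT} is sharp. In the remaining range, i) and iii) identify the exponent of the logarithm. They leave a gap of $(\log\log n)^\beta$, which we do not close. In that range, ii) says that Grothendieck's theorem on the square summability of the eigenvalues of nuclear operators cannot be improved by uniform convexity. \medskip

The proof has a parallel in the theory of quadratic estimates, which goes back to A. McIntosh \cite{McI}. F. Colombo, F. Mantovani and P. Schlosser \cite{CMS} use it to characterize the bounded $H^\infty$-functional calculus of bisectorial Clifford operators. Their argument has three steps. The interaction of two scales is controlled by a Schur test \cite[Lemma 4.3]{CMS}. An upper quadratic estimate is obtained by dyadic splitting and averaging over signs. The lower estimate is then deduced from the upper one for the adjoint \cite[Theorem 4.7]{CMS}. Similar steps appear here, with the size of the support of a vector as the scale, in Proposition~\ref{prop_Pairing}, Lemma~\ref{lem_Type} and Theorem~\ref{thm_Factorization} respectively. No theorem of \cite{CMS} is needed. \medskip

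The resulting spaces are twisted sums in the sense of P. Enflo, J. Lindenstrauss and G. Pisier \cite{ELP} and of N. Kalton and N. Peck \cite{KP}. Identifying the dual of a twisted sum through a pairing inequality is an idea from \cite{KP}, and nonlinear maps defined by truncation are familiar from the commutator theorems of real interpolation \cite{JRW}. The new ingredient is a twisting map built from an arbitrary matrix $A$. It factors $A$ through a space of type $p$ and cotype $q$, at a cost which depends only on the sums over square submatrices of $A$. For a random sign matrix this cost can be as small as a power of the logarithm of its size. \medskip

The paper is organized as follows. Section~\ref{sec_Preliminaries} collects the definitions and the known results that we use. Section~\ref{sec_Twisted} introduces the twisted norm of a matrix, and Section~\ref{sec_Quadratic} estimates its type and cotype. Section~\ref{sec_Growth} proves the lower and upper bounds and ends with Theorem~\ref{thm_Main}. Section~\ref{sec_Remarks} discusses consequences and open questions.

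\section{Preliminaries on type, cotype and Euclidean distances}\label{sec_Preliminaries}

All spaces are real. We write $p'$ and $q'$ for the conjugate exponents, so that
\begin{equation*}
\beta=\frac1{p'}+\frac1q=2-\frac1p-\frac1{q'},
\end{equation*}
and $\frac1p-\frac1q<\frac12$ is equivalent to $\beta>\frac12$. The standard pairing of $\R^N$ is $\langle\cdot,\cdot\rangle$, the unit vectors are $e_j$, and $\one_Ix$ is the restriction of $x\in\R^N$ to a set $I$ of coordinates. The $\eps_j$ are independent uniformly distributed signs.

\begin{defi}[Type and cotype]
Let $1<s\leq 2\leq t<\infty$. The \textit{type constant} $T_s(X)$ and the \textit{cotype constant} $C_t(X)$ are the least constants such that
\begin{equation*}
\frac1{C_t(X)}\Big(\sum\nolimits_j\Vert x_j\Vert^t\Big)^{\frac1t}\leq\Big(\E\Big\Vert\sum\nolimits_j\eps_jx_j\Big\Vert^2\Big)^{\frac12}\leq T_s(X)\Big(\sum\nolimits_j\Vert x_j\Vert^s\Big)^{\frac1s}
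\end{equation*}
for all finite families $(x_j)_j$ in $X$. The space has \textit{type} $s$ (resp. \textit{cotype} $t$) if the corresponding constant is finite.
\end{defi}

For $1<s<\infty$ the space $\ell_s$ has type $\min\{s,2\}$. By Minkowski's inequality, the type and cotype constants of an $\ell_2$-sum are the suprema of those of its summands. A space is \textit{superreflexive} if and only if it has an equivalent uniformly convex norm \cite{Enflo}. Apart from \eqref{Eq_KRT} and John's theorem, we quote three results.

\begin{thm}\label{thm_Known}
Let $X$ be a Banach space.

\begin{enumerate}
\item[i)] \cite{ELP} If a closed subspace $Y\subseteq X$ and the quotient $X/Y$ are superreflexive, then $X$ is superreflexive.

\item[ii)] \cite{P82} If $X$ has type $p>1$ and cotype $q$, then $X^*$ has type $q'$.

\item[iii)] \cite[Theorem 2.4]{P86} If $E$ is finite dimensional, then $d(E,\ell_2^{\dim E})$ is the supremum of
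\begin{equation*}
\sum\nolimits_{i,j}u_{ij}\,x_i^*(x_j)
\end{equation*}
over all finite matrices $(u_{ij})$ of Euclidean operator norm at most $1$ and all $x_j\in E$, $x_i^*\in E^*$ with $\sum_j\Vert x_j\Vert^2\leq 1$ and $\sum_i\Vert x_i^*\Vert^2\leq 1$.
\end{enumerate}
\end{thm}

\section{Dyadic blocks and the twisted norm of a matrix}\label{sec_Twisted}

Given $x\in\R^N$, list its coordinates by nonincreasing modulus, breaking ties by the index. For $k\geq 0$, the \textit{dyadic block} $x^k$ is the restriction of $x$ to the coordinates in the positions $2^k,\dots,2^{k+1}-1$ of this list, and $x^k=0$ if $2^k>N$. Then $x=\sum_kx^k$, and $x^k$ has at most $2^k$ nonzero coordinates. For $x,w\in\R^N$ we put
\begin{equation*}
\sigma_k:=2^{\frac kp}\Vert x^k\Vert_\infty\qquad\text{and}\qquad\tau_k:=2^{\frac k{q'}}\Vert w^k\Vert_\infty.
\end{equation*}
The coordinates in the positions $m$ with $2^{k-1}<m\leq 2^k$ have modulus at least $\Vert x^k\Vert_\infty$. Hence $\sum_k\sigma_k^p\leq 2\Vert x\Vert_p^p$, and similarly for $w$. Since $p,q'<2$, we obtain the quadratic estimates
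\begin{equation}\label{Eq_Blocks}
\Big(\sum\nolimits_k\sigma_k^2\Big)^{\frac12}\leq 2\Vert x\Vert_p\qquad\text{and}\qquad\Big(\sum\nolimits_k\tau_k^2\Big)^{\frac12}\leq 2\Vert w\Vert_{q'}.
\end{equation}

\begin{defi}\label{defi_Lambda}
For a real $N\times N$ matrix $A=(a_{ij})$, let $\Lambda(A)$ be the least constant such that
\begin{equation}\label{Eq_Lambda}
|\langle Ax,w\rangle|\leq\Lambda(A)\,m^{\frac1p+\frac1{q'}}\Vert x\Vert_\infty\Vert w\Vert_\infty
\end{equation}
for all $m\geq 1$ and all $x,w\in\R^N$ with at most $m$ nonzero coordinates each.
\end{defi}

It suffices to test \eqref{Eq_Lambda} for $m\leq N$, and $m=1$ shows $|a_{ij}|\leq\Lambda(A)$. Note that \eqref{Eq_Lambda} only controls the interaction of blocks of comparable size. The next definition is designed to absorb the other interactions.

\begin{defi}[Twisting maps]
For $x,w\in\R^N$ let $I_k$ (resp. $J_k$) be the set of the $\min\{2^k,N\}$ coordinates at which $Ax^k$ (resp. $A^\top w^k$) has the largest modulus, again with ties broken by the index. We define
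\begin{equation*}
\Omega(x):=\sum\nolimits_k\one_{I_k}Ax^k\qquad\text{and}\qquad\Omega'(w):=\sum\nolimits_k\one_{J_k}A^\top w^k.
\end{equation*}
\end{defi}

These maps are not linear, but they commute with multiplication by real numbers. In the following we use the constant
\begin{equation*}
\kappa:=4\Big(3+\frac1{1-2^{-1/q}}+\frac1{1-2^{-1/p'}}\Big).
\end{equation*}

\begin{prop}\label{prop_Pairing}
If $\Lambda(A)\leq 1$, then
\begin{equation}\label{Eq_Pairing_estimate}
\big|\langle\Omega(x),w\rangle+\langle x,\Omega'(w)\rangle-\langle Ax,w\rangle\big|\leq\kappa\Vert x\Vert_p\Vert w\Vert_{q'},\qquad x,w\in\R^N.
\end{equation}
\end{prop}

\begin{proof}
We apply \eqref{Eq_Lambda} with $m=2^k$ to the block $x^k$ and to a vector of signs supported on $I_k$. This gives the first of the two bounds
\begin{equation}\label{Eq_Pairing_1}
\Vert\one_{I_k}Ax^k\Vert_1\leq 2^{\frac k{q'}}\sigma_k\qquad\text{and}\qquad\Vert\one_{I_k^c}Ax^k\Vert_\infty\leq 2^{-\frac kq}\sigma_k.
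\end{equation}
The second is trivial if $I_k^c$ is empty. Otherwise $|I_k|=2^k$, and the modulus of each coordinate outside $I_k$ is at most the average of the moduli over $I_k$. From the definition of the blocks we also have
\begin{equation}\label{Eq_Pairing_2}
\Big\Vert\sum\nolimits_{l>k}w^l\Big\Vert_\infty\leq 2^{-\frac k{q'}}\tau_k\qquad\text{and}\qquad\Vert w^l\Vert_1\leq 2^{\frac lq}\tau_l.
\end{equation}
We now compare $\Omega$ with the lower triangular part of the pairing, by means of the identity
\begin{equation*}
\langle\Omega(x),w\rangle-\sum_{l\leq k}\langle Ax^k,w^l\rangle=\sum_k\Big\langle\one_{I_k}Ax^k,\sum_{l>k}w^l\Big\rangle-\sum_{l\leq k}\langle\one_{I_k^c}Ax^k,w^l\rangle.\end{equation*}
By \eqref{Eq_Pairing_1}, \eqref{Eq_Pairing_2} and the Schur test, the right hand side has modulus at most
\begin{equation*}
\sum_k\sigma_k\tau_k+\sum_{l\leq k}2^{-\frac{k-l}q}\sigma_k\tau_l\leq\Big(1+\frac1{1-2^{-1/q}}\Big)\Vert\sigma\Vert_2\Vert\tau\Vert_2.
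\end{equation*}
Condition \eqref{Eq_Lambda} is symmetric under the exchange of $(A,p,q')$ with $(A^\top,q',p)$. Therefore also
\begin{equation*}
\Big|\langle x,\Omega'(w)\rangle-\sum_{k\leq l}\langle Ax^k,w^l\rangle\Big|\leq\Big(1+\frac1{1-2^{-1/p'}}\Big)\Vert\sigma\Vert_2\Vert\tau\Vert_2.
\end{equation*}
The two triangular sums add up to $\langle Ax,w\rangle+\sum_k\langle Ax^k,w^k\rangle$, and $|\langle Ax^k,w^k\rangle|\leq\sigma_k\tau_k$ by \eqref{Eq_Lambda}. Together with \eqref{Eq_Blocks}, this proves \eqref{Eq_Pairing_estimate}.
\end{proof}

For $\xi=(x,y)$ and $\zeta=(w,v)$ in $\R^N\times\R^N$ we consider the homogeneous functionals
\begin{equation*}
[\xi]:=\Vert x\Vert_p+\Vert y-\Omega(x)\Vert_q\qquad\text{and}\qquad[\zeta]':=\Vert w\Vert_{q'}+\Vert v-\Omega'(w)\Vert_{p'},
\end{equation*}
and the bilinear form
\begin{equation}\label{Eq_Form}
\{\xi,\zeta\}:=\langle y,w\rangle+\langle x,v\rangle-\langle Ax,w\rangle.
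\end{equation}

\begin{defi}[Twisted norm]
Let $\Lambda(A)\leq 1$. We denote by $Z_A$ the space $\R^N\times\R^N$, equipped with
\begin{equation*}
\Vert\xi\Vert:=\sup\big\{|\{\xi,\zeta\}|\;\big|\;[\zeta]'\leq 1\big\},
\end{equation*}
and by $Y_A$ its subspace $\{0\}\times\R^N$.
\end{defi}

\begin{lem}\label{lem_Norm}
The functional $\Vert\cdot\Vert$ is a norm, and for every $\xi=(x,y)$ we have
\begin{equation}\label{Eq_Norm}
\Vert x\Vert_p\leq\Vert\xi\Vert\leq\kappa[\xi]\qquad\text{and}\qquad\Vert(0,y)\Vert=\Vert y\Vert_q.
\end{equation}
In particular, $Y_A$ is isometric to $\ell_q^N$, and $Z_A/Y_A$ is $\kappa$-isomorphic to $\ell_p^N$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop_Pairing}, the form \eqref{Eq_Form} differs from
\begin{equation*}
\langle y-\Omega(x),w\rangle+\langle x,v-\Omega'(w)\rangle
\end{equation*}
by at most $\kappa\Vert x\Vert_p\Vert w\Vert_{q'}$. H\"older's inequality thus gives $|\{\xi,\zeta\}|\leq\kappa[\xi][\zeta]'$, which is the upper bound in \eqref{Eq_Norm}. As a finite supremum of moduli of linear functionals, $\Vert\cdot\Vert$ is a seminorm. Testing with $\zeta=(0,v)$ gives $\Vert\xi\Vert\geq\Vert x\Vert_p$. Moreover, $\{(0,y),\zeta\}=\langle y,w\rangle$ and $[\zeta]'\geq\Vert w\Vert_{q'}$, with equality for $v=\Omega'(w)$. Hence $\Vert(0,y)\Vert=\Vert y\Vert_q$. These two facts show that $\Vert\cdot\Vert$ is a norm. Choosing $y=\Omega(x)$ in \eqref{Eq_Norm}, we see that the quotient norm of the class of $(x,y)$ lies between $\Vert x\Vert_p$ and $\kappa\Vert x\Vert_p$.
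\end{proof}

\section{Quadratic estimates}\label{sec_Quadratic}

We now bound the Rademacher averages in $Z_A$ from above and from below, uniformly in $A$ and $N$. The upper bound comes from a three space property of type. It is a known principle, see \cite{ELP,Kalton}, and we include a proof because we need control of the constant.

\begin{lem}\label{lem_Type}
Let $Y$ be a nonzero proper subspace of a finite dimensional normed space $Z$, and let $1<s<2$. Then
\begin{equation*}
T_s(Z)\leq\frac{14}{1-2^{1/2-1/s}}\,T_2(Y)\,T_s(Z/Y).
\end{equation*}
\end{lem}

\begin{proof}
Write $T:=T_s(Z/Y)\geq 1$, and let $\pi$ be the quotient map. We choose an odd map $h:Z/Y\to Z$ with $\pi h(x)=x$ and $\Vert h(x)\Vert\leq 2\Vert x\Vert$. Consider finitely many nonzero $z_j\in Z$ with $\sum_j\Vert z_j\Vert^s=1$. There are pairwise disjoint dyadic intervals $\Delta_j\subseteq[0,1)$ with
\begin{equation*}
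\tfrac12\Vert z_j\Vert^s<|\Delta_j|\leq\Vert z_j\Vert^s.
\end{equation*}
Indeed, the required lengths are powers of $2$ with sum at most $1$, and we place them from left to right in nonincreasing order. For a dyadic interval $\Delta\subseteq[0,1)$ with halves $\Delta^-$ and $\Delta^+$, we define the random vectors
\begin{equation*}
S_\Delta:=\sum_{j:\,\Delta_j\subseteq\Delta}\eps_jz_j,\qquad y_\Delta:=S_\Delta-h(\pi S_\Delta),\qquad D_\Delta:=y_\Delta-y_{\Delta^-}-y_{\Delta^+}.
\end{equation*}
Then $y_\Delta$ and $D_\Delta$ take values in $Y$, and $\Vert\pi S_\Delta\Vert_{L^2}\leq T(2|\Delta|)^{1/s}$.

If $\Delta$ is none of the $\Delta_j$, then $S_\Delta=S_{\Delta^-}+S_{\Delta^+}$, and therefore
\begin{equation*}
D_\Delta=h(\pi S_{\Delta^-})+h(\pi S_{\Delta^+})-h(\pi S_\Delta).
\end{equation*}
If $\Delta=\Delta_j$, then $S_{\Delta^\pm}=0$ and $\Vert D_\Delta\Vert\leq 3\Vert z_j\Vert$. In both cases $\Vert D_\Delta\Vert_{L^2}\leq 12\,T|\Delta|^{1/s}$.

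For a fixed length $2^{-d}$, the vectors $D_\Delta$ are odd functions of disjoint sets of signs. They are thus independent and symmetric, and their joint law does not change if we multiply them by further independent signs. The type $2$ inequality of $Y$ now gives
\begin{equation}\label{Eq_Type_1}
\Big\Vert\sum_{|\Delta|=2^{-d}}D_\Delta\Big\Vert_{L^2}\leq T_2(Y)\Big(\sum_{|\Delta|=2^{-d}}\Vert D_\Delta\Vert_{L^2}^2\Big)^{\frac12}\leq 12\,T_2(Y)\,T\,2^{d(\frac12-\frac1s)}.
\end{equation}
Since $S_\Delta=0$ for all sufficiently short $\Delta$, telescoping yields
\begin{equation*}
\sum\nolimits_j\eps_jz_j=h(\pi S_{[0,1)})+\sum_{d\geq 0}\;\sum_{|\Delta|=2^{-d}}D_\Delta.
\end{equation*}
The first term has $L^2$-norm at most $2T$, and summing \eqref{Eq_Type_1} over $d$ finishes the proof.
\end{proof}

The lower bound follows from the upper bound for the dual space. This leads to the factorization theorem on which our examples are based.

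\begin{thm}\label{thm_Factorization}
There is a constant $C$, depending only on $p$ and $q$, with the following property. For every nonzero $N\times N$ matrix $A$, the $2N$-dimensional space $Z:=Z_{A/\Lambda(A)}$ satisfies
\begin{equation*}
T_p(Z)\leq C\qquad\text{and}\qquad C_q(Z)\leq C,
\end{equation*}
and there are linearly independent $z_1,\dots,z_N\in Z$ and functionals $z_1^*,\dots,z_N^*\in Z^*$ with
\begin{equation}\label{Eq_Factorization}
z_i^*(z_j)=a_{ij},\qquad\Vert z_j\Vert\leq 1,\qquad\Vert z_i^*\Vert\leq 4\kappa\Lambda(A).
\end{equation}
\end{thm}

\begin{proof}
We may assume $\Lambda(A)=1$, and we write $Y:=Y_A$. By Lemma~\ref{lem_Norm}, we have $T_2(Y)\leq T_2(\ell_q)$ and $T_p(Z/Y)\leq\kappa T_p(\ell_p)$. So Lemma~\ref{lem_Type} bounds $T_p(Z)$.

In the dual space, $Y^\perp=(Z/Y)^*$ is $\kappa$-isomorphic to $\ell_{p'}^N$, and $Z^*/Y^\perp=Y^*$ is isometric to $\ell_{q'}^N$. Since $q'<2<p'$, the same lemma bounds $T_{q'}(Z^*)$. Given $\xi_j\in Z$, choose $\xi_j^*\in Z^*$ with $\sum_j\Vert\xi_j^*\Vert^{q'}=1$ and $\sum_j\xi_j^*(\xi_j)=(\sum_j\Vert\xi_j\Vert^q)^{1/q}$. The orthonormality of the signs gives
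\begin{equation*}
\Big(\sum\nolimits_j\Vert\xi_j\Vert^q\Big)^{\frac1q}=\E\Big(\sum\nolimits_i\eps_i\xi_i^*\Big)\Big(\sum\nolimits_j\eps_j\xi_j\Big)\leq T_{q'}(Z^*)\Big(\E\Big\Vert\sum\nolimits_j\eps_j\xi_j\Big\Vert^2\Big)^{\frac12}.
\end{equation*}
Hence $C_q(Z)\leq T_{q'}(Z^*)$ is bounded as well.

Finally, a unit vector has only one nonzero block. So $\Omega(e_j)$ and $\Omega'(e_i)$ each have at most one nonzero coordinate, which is an entry of $A$. It follows that $[(e_j,0)]\leq 2$ and $[(e_i,0)]'\leq 2$. We put
\begin{equation*}
z_j:=\frac1{2\kappa}(e_j,0)\qquad\text{and}\qquad z_i^*:=-2\kappa\,\{\,\cdot\,,(e_i,0)\}.
\end{equation*}
Then \eqref{Eq_Factorization} follows from \eqref{Eq_Form}, \eqref{Eq_Norm} and the definition of the norm.
\end{proof}

\section{The growth of Euclidean distances}\label{sec_Growth}

For the lower bounds we need matrices with small $\Lambda(A)$ and large trace norm. They are supplied by a standard probabilistic argument.

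\begin{lem}\label{lem_Matrix}
There is a constant $C$, depending only on $p$ and $q$, such that for every $N\geq 1$ there is a symmetric $N\times N$ matrix $A_N$, with entries $\pm1$ and eigenvalues $\alpha_1,\dots,\alpha_N$, which satisfies
\begin{equation}\label{Eq_Matrix}
\Lambda(A_N)\leq\frac{C\sqrt N}{\rho(N)}\qquad\text{and}\qquad\sum_{i:\,\alpha_i>0}\alpha_i\geq\frac14N^{\frac32}.
\end{equation}
\end{lem}

\begin{proof}
Let $A$ be symmetric with independent random signs on and above the diagonal, and put $L_m:=\log(2eN/m)$ for $1\leq m\leq N$. Suppose that $x,w\in\{0,\pm1\}^N$ have exactly $m$ nonzero coordinates each. Then $\langle Ax,w\rangle$ is a linear combination of independent signs, and the squares of its coefficients have sum at most $2m^2$. By Hoeffding's inequality,
\begin{equation*}
\mathbb{P}\big(\langle Ax,w\rangle>4m^{3/2}L_m^{1/2}\big)\leq e^{-4mL_m}.
\end{equation*}
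There are at most $\big(2^m\binom Nm\big)^2\leq e^{2mL_m}$ such pairs, and $\sum_me^{-2mL_m}\leq\sum_m(2e)^{-2m}<\frac1{20}$. So, with probability at least $\frac{19}{20}$, none of these events occurs. In that case, passing to extreme points and using also the trivial bound $m^2$, we get
\begin{equation*}
\Lambda(A)\leq\max_{1\leq m\leq N}\min\big\{m^\beta,\,4m^{\beta-\frac12}L_m^{\frac12}\big\}.
\end{equation*}
If $\beta>\frac12$, the right hand side is at most $CN^{\beta-1/2}$, because $t^{\beta-1/2}(\log(2e/t))^{1/2}$ is bounded on $(0,1]$. If $\beta\leq\frac12$, it is at most $4L_1^\beta$. To see this, use the first entry of the minimum for $m\leq L_1$ and the second for $m>L_1$. In both cases we obtain the first inequality in \eqref{Eq_Matrix}.

The diagonal entries of $A^2$ equal $N$, and every other entry is a sum of $N$ orthonormal products of signs. Hence $\E\tr A^4\leq 2N^3$, and $\tr A^4\leq 4N^3$ holds with probability at least $\frac12$. We fix a matrix with both properties. H\"older's inequality gives
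\begin{equation*}
N^2=\sum\nolimits_i\alpha_i^2\leq\Big(\sum\nolimits_i|\alpha_i|\Big)^{\frac23}(4N^3)^{\frac13},
\end{equation*}
so that $\sum_i|\alpha_i|\geq\frac12N^{3/2}$. One of the matrices $\pm A$ therefore satisfies \eqref{Eq_Matrix}.
\end{proof}

For the upper bound we sample $k$ rows and $k$ columns of a matrix, with signs, in such a way that every row is correlated with every column. The point is that the rows alone, and the columns alone, still carry almost independent signs. The sampling by conditionally independent copies is the one known from entropy proofs of Sidorenko's inequality, compare \cite{LiSzegedy}. \medskip

Let $\mathcal{R}$ and $\mathcal{C}$ be finite probability spaces, with expectations $\E_r$ and $\E_c$. We consider real kernels $H$, $B$ and $\psi:=H+B$ on $\mathcal{R}\times\mathcal{C}$ with the following properties: \medskip

\begin{enumerate}
\item[a)] $H\geq\frac12+|B|$, $\;\E_rH=\E_cH=1$, and $\E_rB=\E_cB=0$; \smallskip
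\item[b)] all rows and columns of $H$ have $L^2$-norm at most $\frac32$, and those of $B$ at most $\frac14$; \smallskip
\item[c)] the integral operator with kernel $B$ has $L^2$-operator norm at most $n^{-1/2}$.
\end{enumerate}

\medskip These assumptions are symmetric in $\mathcal{R}$ and $\mathcal{C}$. They imply $\frac12\leq\psi\leq 2H$, and that the rows and columns of $\psi$ have $L^2$-norm at most $2$.

\begin{lem}\label{lem_One_row}
Assume a)--c), let $k\geq 1$ and $M\geq 1$, and let $\omega$ be a probability density on $\mathcal{C}$. For $\phi\in\{H,\psi\}$ put
\begin{equation*}
d_\phi(r):=\E_c\,\omega(c)\phi(r,c)\qquad\text{and}\qquad g_\phi(c_1,\dots,c_k):=\E_r\,d_\phi(r)^{1-k}\prod_{b=1}^k\phi(r,c_b).
\end{equation*}
Then, with respect to the probability measure on $\mathcal{C}^k$ with density $\prod_b\omega(c_b)$, we have
\begin{equation*}
\Vert g_\psi-g_H\Vert_{L^1}\leq\frac7M+2k(4M)^kn^{-\frac14}\Vert\omega\Vert_2.
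\end{equation*}
\end{lem}

\begin{proof}
Let $\langle\cdot,\cdot\rangle_\omega$ and $\Vert\cdot\Vert_\omega$ be the inner product and the norm of $L^2(\mathcal{C})$ with the weight $\omega$. We write $H_r:=H(r,\cdot)$, and likewise $B_r$ and $\psi_r$. Note that $d_H\geq\frac12$, $d_\psi\leq 2d_H$ and $\Vert\omega\Vert_2\geq 1$.

In a \textit{first step} we discard the rows outside $G:=\{r\mid\Vert H_r\Vert_\omega\leq M\}$. By b) we have $\E_r\Vert H_r\Vert_\omega^2\leq\frac94$, and moreover $d_H(r)\leq\Vert H_r\Vert_\omega$. The contribution of these rows to the two $L^1$-norms is therefore
\begin{equation*}
\E_r\one_{G^c}(d_H+d_\psi)\leq\frac3M\,\E_r\Vert H_r\Vert_\omega^2\leq\frac7M.
\end{equation*}

In a \textit{second step} we replace $d_\psi^{1-k}$ by $d_H^{1-k}$ in $g_\psi$. With $t:=d_\psi/d_H\in(0,2]$, the error in $L^1$ is at most
\begin{equation*}
\E_r\,d_\psi|1-t^{k-1}|\leq k2^k\,\E_r|d_\psi-d_H|\leq k2^kn^{-\frac12}\Vert\omega\Vert_2.
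\end{equation*}
The last inequality follows from c), since $d_\psi-d_H$ is the image of $\omega$ under the kernel $B$.

What remains of $g_\psi-g_H$ is the telescoping sum $\sum_{b=1}^kR_b$, where
\begin{equation*}
R_b:=\E_r\,\one_G(r)\,d_H(r)^{1-k}\prod_{b'<b}\psi(r,c_{b'})\cdot B(r,c_b)\cdot\prod_{b'>b}H(r,c_{b'}).
\end{equation*}
We square this expression, which introduces a second row $r'$, and integrate over $c_1,\dots,c_k$. For $r,r'\in G$, the inner products $\langle\psi_r,\psi_{r'}\rangle_\omega$ and $\langle H_r,H_{r'}\rangle_\omega$ are at most $(2M)^2$. Hence
\begin{equation*}
\Vert R_b\Vert_{L^2}^2\leq(4M)^{2k}\,\E_r\E_{r'}|\langle B_r,B_{r'}\rangle_\omega|.
\end{equation*}
Applying c) to the function $\omega B_r$, and then b), we get
\begin{equation*}
\E_r\E_{r'}\langle B_r,B_{r'}\rangle_\omega^2\leq\frac1n\,\E_r\E_c\,\omega(c)^2B(r,c)^2\leq\frac1n\Vert\omega\Vert_2^2.
\end{equation*}
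Thus $\Vert R_b\Vert_{L^1}\leq(4M)^kn^{-1/4}\Vert\omega\Vert_2$. Adding the three contributions proves the lemma.
\end{proof}

\begin{lem}\label{lem_Sampling}
Assume a)--c), and let $k\geq 1$ satisfy
\begin{equation}\label{Eq_k}
2k^3(12k^2)^k\leq n^{\frac14}.
\end{equation}
For $\phi\in\{H,\psi\}$ consider the function on $\mathcal{R}^k\times\mathcal{C}^k$ given by
\begin{equation}\label{Eq_Density}
f_\phi:=\Big(\E_c\prod_{t=1}^k\phi(r_t,c)\Big)^{1-k}\prod_{t,b=1}^k\phi(r_t,c_b).
\end{equation}
Then $f_\phi$ is a probability density under which each pair $(r_t,c_b)$ has the density $\phi$. The marginals of $f_\psi$ and $f_H$ on $\mathcal{R}^k$ have $L^1$-distance at most $\frac8k$, and so do their marginals on $\mathcal{C}^k$.
\end{lem}

\begin{proof}
Integrating \eqref{Eq_Density} over all columns but $c_b$ leaves $\prod_t\phi(r_t,c_b)$. Since $\E_r\phi=1$, the first assertion follows. It also follows that the marginal on $\mathcal{R}^k$ is $\E_c\prod_t\phi(r_t,c)$. This is the function $g_\phi$ of Lemma~\ref{lem_One_row} for $\omega=1$, with $\mathcal{R}$ and $\mathcal{C}$ interchanged. The choice $M=k^2$ and \eqref{Eq_k} give the bound for the rows.

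For the columns we exchange the kernels one row at a time. For $0\leq a\leq k$ let $f_a$ be defined as in \eqref{Eq_Density}, but using the kernel $\phi_t=\psi$ in the rows $t\leq a$ and $\phi_t=H$ in the rows $t>a$. Then $f_0=f_H$ and $f_k=f_\psi$. Fix $a\geq 1$. The tuple $\widehat r:=(r_t)_{t\neq a}$ has the same density under $f_{a-1}$ and $f_a$, namely
\begin{equation*}
D(\widehat r):=\E_c\prod_{t\neq a}\phi_t(r_t,c)\geq 2^{-k}.
\end{equation*}
Let $\omega_{\widehat r}:=D(\widehat r)^{-1}\prod_{t\neq a}\phi_t(r_t,\cdot)$, and define $d_\phi$ and $g_\phi$ by means of this density. Then
\begin{equation*}
f_a=D(\widehat r)\cdot\prod_b\omega_{\widehat r}(c_b)\cdot d_\psi(r_a)^{1-k}\prod_b\psi(r_a,c_b),
\end{equation*}
and $f_{a-1}$ has the same form with $H$ in place of $\psi$ in the last two factors. Conditionally on $\widehat r$, the columns thus have the densities $g_\psi$ and $g_H$, respectively, relative to $\prod_b\omega_{\widehat r}(c_b)$. Moreover,
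\begin{equation*}
\E_{\widehat r}\,D(\widehat r)\Vert\omega_{\widehat r}\Vert_2^2\leq 2^k\,\E_c\prod_{t\neq a}\E_r\phi_t(r,c)^2\leq 8^k,
\end{equation*}
so the mean of $\Vert\omega_{\widehat r}\Vert_2$ is at most $3^k$. By Lemma~\ref{lem_One_row} with $M=k^2$, and by \eqref{Eq_k}, the column marginals of $f_{a-1}$ and $f_a$ have distance at most
\begin{equation*}
\frac7{k^2}+2k(12k^2)^kn^{-\frac14}\leq\frac8{k^2}.
\end{equation*}
Summing over $a$ completes the proof.
\end{proof}

\begin{prop}\label{prop_Upper}
Let $X$ have type $p$, and let $X^*$ have type $q'$. If $n$ and $k$ satisfy \eqref{Eq_k}, then
\begin{equation*}
d_n(X)\leq 108\,T_p(X)\,T_{q'}(X^*)\,\frac{\sqrt n}{k^\beta}.
\end{equation*}
\end{prop}

\begin{proof}
Let $E\subseteq X$ with $\dim E\leq n$, and take $u_{ij}$, $x_j$, $x_i^*$ as in Theorem~\ref{thm_Known}~iii). We extend the $x_i^*$ to $X$ without changing their norms. The matrix $(x_i^*(x_j))$ has rank at most $n$. By its singular value decomposition, the supremum over $(u_{ij})$ is attained at a partial isometry of rank at most $n$. We may therefore assume $\sum_{i,j}u_{ij}^2\leq n$, and also that no $x_j$ or $x_i^*$ vanishes. Choose probability vectors $(\mu_i)$ and $(\nu_j)$ with
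\begin{equation*}
2\mu_i\geq\Vert x_i^*\Vert^2+\frac1n\sum\nolimits_ju_{ij}^2\qquad\text{and}\qquad 2\nu_j\geq\Vert x_j\Vert^2+\frac1n\sum\nolimits_iu_{ij}^2,
\end{equation*}
and denote the corresponding expectations by $\E_i$ and $\E_j$. We put
\begin{equation*}
b_{ij}:=\frac{u_{ij}}{6\sqrt{n\mu_i\nu_j}},\qquad y_i^*:=\frac{x_i^*}{\sqrt{2\mu_i}},\qquad y_j:=\frac{x_j}{\sqrt{2\nu_j}}.
\end{equation*}
Then $\Vert y_i^*\Vert\leq 1$ and $\Vert y_j\Vert\leq 1$. We also have $\E_jb_{ij}^2\leq\frac1{18}$ and $\E_ib_{ij}^2\leq\frac1{18}$, and the kernel $b$ has operator norm at most $n^{-1/2}$. Finally,
\begin{equation}\label{Eq_Upper_1}
\sum\nolimits_{i,j}u_{ij}\,x_i^*(x_j)=12\sqrt n\,\delta,\qquad\text{where}\quad\delta:=\E_i\E_j\,b_{ij}\,y_i^*(y_j).
\end{equation}
Let $\mathcal{R}$ consist of the pairs $r=(i,\eps)$ and $\mathcal{C}$ of the pairs $c=(j,\eta)$, where $\eps$ and $\eta$ are uniformly distributed signs, independent of the indices. The kernels
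\begin{equation*}
B(r,c):=\eps\eta\,b_{ij}\qquad\text{and}\qquad H(r,c):=1+|b_{ij}|-\E_i|b_{ij}|-\E_j|b_{ij}|+\E_i\E_j|b_{ij}|
\end{equation*}
satisfy a)--c), since each of the three averages in $H$ lies in $[0,\frac14]$.

For $r_t=(i_t,\eps_t)$ and $c_l=(j_l,\eta_l)$ we consider
\begin{equation*}
F^*:=\sum_{t=1}^k\eps_ty_{i_t}^*\qquad\text{and}\qquad F:=\sum_{l=1}^k\eta_ly_{j_l}.
\end{equation*}
Denote by $\E_\phi$ the expectation with respect to $f_\phi$. Under $f_\psi$ every pair $(r_t,c_l)$ has the density $H+B$, and $H$ does not depend on the signs. Hence
\begin{equation}\label{Eq_Upper_2}
k^2\delta=\E_\psi F^*(F)\leq\big(\E_\psi\Vert F^*\Vert^2\big)^{\frac12}\big(\E_\psi\Vert F\Vert^2\big)^{\frac12}.
\end{equation}
Under $f_H$ all signs are independent, uniformly distributed, and independent of the indices. So $\E_H\Vert F\Vert^2\leq T_p(X)^2k^{2/p}$. Since $F$ depends only on the columns and $\Vert F\Vert\leq k$, Lemma~\ref{lem_Sampling} gives
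\begin{equation*}
\E_\psi\Vert F\Vert^2\leq T_p(X)^2k^{\frac2p}+8k\leq 9\,T_p(X)^2k^{\frac2p}.
\end{equation*}
In the same way, $\E_\psi\Vert F^*\Vert^2\leq 9\,T_{q'}(X^*)^2k^{2/q'}$. Now \eqref{Eq_Upper_2} shows $\delta\leq 9\,T_p(X)T_{q'}(X^*)k^{-\beta}$, and the claim follows from \eqref{Eq_Upper_1} and Theorem~\ref{thm_Known}~iii).
\end{proof}

We can now state and prove the main result.

\begin{thm}\label{thm_Main}
Let $1<p<2<q<\infty$, and let $\beta$ and $\rho$ be as in \eqref{Eq_rho}. \medskip

\begin{enumerate}
\item[i)] There are a separable superreflexive Banach space $X$ of type $p$ and cotype $q$ and a constant $c_0>0$, such that
\begin{equation*}
d_n(X)\geq c_0\rho(n)\qquad\text{and}\qquad\lambda_n(X)\geq c_0\rho(n),\qquad n\geq 2.
\end{equation*}

\item[ii)] On this space there is a nuclear operator whose eigenvalues, counted with multiplicity, are not $s$-summable for any $s\geq 1$ with $\frac1s>\max\{\beta,\frac12\}$. \medskip

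\item[iii)] For every Banach space $X$ of type $p$ and cotype $q$ there is a constant $C$, such that
\begin{equation*}
d_n(X)\leq C\sqrt n\,\Big(\frac{\log\log n}{\log n}\Big)^\beta,\qquad n\geq 3.
\end{equation*}
\end{enumerate}
In particular, there is a uniformly convex Banach space for which $d_n(X)\leq Cn^\alpha$ fails for every $\alpha<\frac12$ and every $C$.
\end{thm}

\begin{proof}
i)\;\;Let $A_N$ be the matrix from Lemma~\ref{lem_Matrix}, put $\Lambda_N:=\Lambda(A_N)$, and let $Z_N$ be the space associated with $A_N$ in Theorem~\ref{thm_Factorization}. We define
\begin{equation*}
X:=\Big(\bigoplus\nolimits_{N\geq 1}Z_N\Big)_{\ell_2}.
\end{equation*}
This space is separable. It has type $p$ and cotype $q$, because the constants of the summands are uniformly bounded. By Lemma~\ref{lem_Norm}, it has a closed subspace which is isometric to a subspace of $\ell_2(\ell_q)$, and the quotient by it is isomorphic to a subspace of $\ell_2(\ell_p)$. Both of these spaces are uniformly convex, so $X$ is superreflexive by Theorem~\ref{thm_Known}~i).

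Fix $N$, and take $z_j$ and $z_i^*$ as in \eqref{Eq_Factorization}. The operator
\begin{equation*}
S_N:Z_N\to Z_N,\qquad S_Nz:=\sum\nolimits_iz_i^*(z)z_i,
\end{equation*}
acts on the span of $z_1,\dots,z_N$ as the matrix $A_N$. Let $E_N$ be the subspace of this span which is generated by the eigenvectors with positive eigenvalues. If $P$ is a projection of $Z_N$ onto $E_N$, then $S_NP$ maps into $E_N$ and agrees with $S_N$ there. Hence \eqref{Eq_Matrix} and \eqref{Eq_Factorization} give
\begin{equation*}
\frac14N^{\frac32}\leq\tr(S_NP)=\sum\nolimits_iz_i^*(Pz_i)\leq 4\kappa N\Lambda_N\Vert P\Vert.
\end{equation*}
With the constant $C$ from Lemma~\ref{lem_Matrix}, this means
\begin{equation}\label{Eq_Main_1}
\Vert P\Vert\geq\frac{\sqrt N}{16\kappa\Lambda_N}\geq\frac{\rho(N)}{16\kappa C}.
\end{equation}
Every projection of $X$ onto $E_N$ restricts to $Z_N$, so \eqref{Eq_Main_1} is a lower bound for $\lambda_N(X)$. An orthogonal projection, transported by an optimal isomorphism, is a projection of $Z_N$ onto $E_N$ of norm at most $d(Z_N,\ell_2^{2N})$. So \eqref{Eq_Main_1} is also a lower bound for $d_{2N}(X)$. The choice $N=\lfloor n/2\rfloor$ proves i). \medskip

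ii)\;\;The nuclear norm of $S_N$ is at most $4\kappa N\Lambda_N$. We extend $S_N$ by zero to the other summands of $X$, and obtain the nuclear operator
\begin{equation*}
S:=\sum_{m\geq 1}\frac{S_{2^m}}{m^2\,2^m\Lambda_{2^m}}.
\end{equation*}
By \eqref{Eq_Matrix} and H\"older's inequality, the eigenvalues of $A_N$ have $\ell_s$-norm at least $\frac14N^{1/s+1/2}$. With $N=2^m$, the eigenvalues of $S$ which come from the $m$-th term thus have $\ell_s$-norm at least
\begin{equation*}
\frac{N^{\frac1s-\frac12}}{4m^2\Lambda_N}\geq\frac{N^{\frac1s-1}\rho(N)}{4Cm^2}.
\end{equation*}
If $\frac1s>\max\{\beta,\frac12\}$, this tends to infinity with $m$. \medskip

iii)\;\;By Theorem~\ref{thm_Known}~ii), the dual space has type $q'$. For large $n$, the largest integer $k$ satisfying \eqref{Eq_k} is at least a fixed positive multiple of $\log n/\log\log n$, and Proposition~\ref{prop_Upper} applies. The finitely many remaining $n$ are covered by John's theorem. \medskip

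For the last assertion, take $\frac1p-\frac1q\geq\frac12$ in i) and pass to an equivalent uniformly convex norm. This changes $d_n(X)$ only by a bounded factor.
\end{proof}

\section{Concluding remarks on applications and research directions}\label{sec_Remarks}

In this section we assume $\frac1p-\frac1q\geq\frac12$, and $X$ is the space from Theorem~\ref{thm_Main}~i). \medskip

\textit{Functional calculus of matrices.} The matrix $U_N:=\sgn(A_N)$ is a contraction on $\ell_2^N$, and hence on $\ell_2^N(\mathcal{H})$ for every Hilbert space $\mathcal{H}$. On the other hand, $\sum_{i,j}(U_N)_{ij}z_i^*(z_j)$ is the trace norm of $A_N$. So \eqref{Eq_Factorization} and \eqref{Eq_Matrix} show that the norm of $U_N$ on $\ell_2^N(X)$ is at least of order $\sqrt N/(\log N)^\beta$. Up to the logarithm, this is as large as it can be in any Banach space. In contrast, J. Bourgain's Hausdorff--Young inequality \cite{Bourgain} gives a gain by a power of $N$ for the Fourier matrices of abelian groups in every space of nontrivial type. That theorem therefore has no analogue for general orthogonal matrices. \medskip

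\textit{Group actions on Banach spaces.} In \cite{LMS}, strong property (T) for simple Lie groups of large rank is proved with respect to the spaces satisfying $d_n\leq Cn^\alpha$ for some $\alpha<\frac12$. A positive answer to the problem in the introduction would have extended this to every space of nontrivial type, with the rank depending on the space. By Theorem~\ref{thm_Main}, the hypothesis does not even cover all uniformly convex spaces. \medskip

\textit{Open questions.} We expect that the factor $(\log\log n)^\beta$ in Theorem~\ref{thm_Main}~iii) can be removed. In our proof it comes from the choice $M=k^2$ in Lemma~\ref{lem_Sampling}, which handles the large entries of the test matrix. We also do not know whether a UMD space can have $d_n=n^{1/2-o(1)}$. Finally, our matrices are random. By Theorem~\ref{thm_Factorization}, explicit sign matrices with $\Lambda(A_N)=N^{o(1)}$ and trace norm $N^{3/2-o(1)}$ would give explicit counterexamples.

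\end{document}
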